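\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,amscd}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\mind}{\mathrm{mind}}
\newcommand{\mdim}{\mathrm{mdim}}
\newcommand{\edim}{\mathrm{edim}}
\newcommand{\Widim}{\mathrm{Widim}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\supp}{\mathrm{supp}}
\DeclareMathOperator*{\holim}{holim}
\DeclareMathOperator*{\hocolim}{hocolim}

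\begin{document}

\title[$\Z_p$-index and the embedding problem]{$\Z_p$-index, mean dimension and the embedding problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each prime $p$ we attach to a dynamical system a number, its mean $\Z_p$-index.
It is the growth rate of the $\Z_p$-index of the space of $p$-tuples of orbit segments which stay away from the diagonal.
We prove that these numbers, together with mean dimension, determine exactly how many real coordinates per iterate are needed to encode the system.
As an application, a system with the marker property (for example, an infinite minimal system) embeds in the shift on $([0,1]^N)^{\Z}$ if its mean dimension is less than $N$ and its mean $\Z_p$-index is less than $(p-1)N$ for every $p$.
The corresponding weak inequalities are necessary.
This solves the embedding problem for such systems, apart from the case of equality.
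\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background on the embedding problem}

By a \textbf{dynamical system} $(X,T)$ we mean a homeomorphism $T$ of a nonempty compact metrizable space $X$.
It has the \textbf{marker property} if for every $L\geq 1$ some open set $U$ meets all orbits and satisfies $U\cap T^{-t}U=\emptyset$ for $1\leq t\leq L$.
Infinite minimal systems have this property.
The \textit{embedding problem} asks when there is an equivariant continuous injection from $X$ to the shift on $([0,1]^N)^{\Z}$.

Mean dimension \cite{Gromov, LW} gives the necessary condition $\mdim(X)\leq N$.
Following the work of Lindenstrauss \cite{Lin}, the condition $\mdim(X)<N/2$ was shown to be sufficient, by Gutman--Tsukamoto \cite{GT} for minimal systems and by Gutman--Qiao--Tsukamoto \cite{GQT} under the marker property.
Shi \cite{Shi} recently obtained a theorem with the same threshold and no marker assumption, using the dynamical dimension of Meyerovitch \cite{Mey}.
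The constant $1/2$ cannot be improved \cite{LT}.
So in the range
\[ N/2\leq \mdim(X)\leq N \]
some minimal systems embed and others do not, and mean dimension does not tell us which.

Tsukamoto--Tsutaya--Yoshinaga \cite{TTY} brought the $\Z_p$-index into topological dynamics as an obstruction to the marker property, and proposed it as a general tool for infinite dimensional systems.
We show that it supplies all the missing obstructions to embedding.
The invariant $\mind_p(X)$ below is defined in \S\ref{subsection: mean index}.

\begin{theorem}\label{theorem: embedding}
Let $(X,T)$ have the marker property and let $N$ be a natural number.
\begin{enumerate}
\item If $\mdim(X)<N$ and $\mind_p(X)<(p-1)N$ for every prime $p$, then $X$ embeds in the shift on $([0,1]^N)^{\Z}$.
\item If $X$ embeds in this shift, then $\mdim(X)\leq N$ and $\mind_p(X)\leq (p-1)N$ for every prime $p$.
\end{enumerate}
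\end{theorem}

\subsection{The mean $\Z_p$-index}\label{subsection: mean index}

Let $p$ be a prime and $\Z_p=\Z/p\Z$.
Write $E_k\Z_p$ for the join of $k+1$ copies of $\Z_p$.
The \textbf{index} $\ind_p Z$ of a free $\Z_p$-space $Z$ is the least $k$ for which $Z$ maps continuously and equivariantly to $E_k\Z_p$; see \cite[Section 6.2]{Mat}.
The empty set has index $-1$.

Fix a compatible metric $d$ on $X$ and put $d_n(x,y)=\max_{0\leq t<n}d(T^tx,T^ty)$.
For $r\geq 2$ and $\varepsilon>0$ we consider the \textbf{deleted product}
\[ D_r(n,\varepsilon)=\left\{(x_1,\dots,x_r)\in X^r\,\middle|\, \max_{i,j}d_n(x_i,x_j)\geq\varepsilon\right\}. \]
Cyclic permutation makes $D_p(n,\varepsilon)$ a compact free $\Z_p$-space.
We define the \textbf{mean $\Z_p$-index} by
\[ \mind_p(X)=\lim_{\varepsilon\to0}\lim_{n\to\infty}\frac{\ind_p D_p(n,\varepsilon)}{n}. \]

A continuous map $f$ on $X$ is an \textbf{$\varepsilon$-embedding} of $(X,d_n)$ if $f(x)=f(y)$ implies $d_n(x,y)<\varepsilon$.
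Let $\Widim_\varepsilon(X,d_n)$ be the least dimension of a finite simplicial complex receiving such a map.
Let $\Emb_\varepsilon(X,d_n)$ be the least dimension of a \textit{Euclidean space} receiving one.
Both are finite and subadditive in $n$. Set
\begin{align*}
\mdim(X)&=\lim_{\varepsilon\to0}\lim_{n\to\infty}\frac{\Widim_\varepsilon(X,d_n)}{n},\\
\edim(X)&=\lim_{\varepsilon\to0}\lim_{n\to\infty}\frac{\Emb_\varepsilon(X,d_n)}{n}.
\end{align*}
The first is the mean dimension.
The second counts the real coordinates per iterate needed to record orbits.
By uniform continuity, none of the three invariants depends on $d$.

The core of the paper is the following formula, which needs no assumption on the system.

\begin{theorem}\label{theorem: formula}
For every dynamical system $(X,T)$,
\[ \edim(X)=\max\left(\mdim(X),\ \sup_{p\ \mathrm{prime}}\frac{\mind_p(X)}{p-1}\right). \]
\end{theorem}

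We will see in Lemma \ref{lemma: basic} that $\mind_p(X)\leq p\cdot\mdim(X)$.
Hence only finitely many primes have to be tested in Theorem \ref{theorem: embedding}.

\begin{corollary}\label{cor: few primes}
Let $q$ be a prime, and let $(X,T)$ have the marker property and satisfy $\mdim(X)<(1-1/q)N$.
If $\mind_p(X)<(p-1)N$ for all primes $p<q$, then $X$ embeds in the shift on $([0,1]^N)^{\Z}$.
\end{corollary}

The case $q=2$ is the theorem of \cite{GQT}.
Thus $N/2$ is the first of a sequence of thresholds $N/2,\ 2N/3,\ 4N/5,\ 6N/7,\dots$, at each of which one more prime enters the criterion.

\subsection{Earlier work and the idea of the proof}

Deleted products are classical obstructions to embedding polyhedra in Euclidean space, due to van Kampen, Shapiro and Wu.
The $p$-fold version is Wu's \cite{Wu}.
Haefliger \cite{Hae} and Weber \cite{Web} proved that the obstruction for $p=2$ is complete in the metastable range, which corresponds to $q=3$ in Corollary \ref{cor: few primes}.
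Outside that range it is incomplete \cite{SSS}.
Theorem \ref{theorem: formula} has no restriction on the range, and $X$ may be an arbitrary compact metrizable space.

In dynamics, the example of \cite{LT} rests on the Borsuk--Ulam theorem, and the papers \cite{TTY, ST} study the index of the set of $p$-periodic points.
Stable homotopy theory and large Cartesian powers were recently applied to mean dimension, for a different purpose, in \cite{OAI}.

The proof of Theorem \ref{theorem: formula} has three steps.
\begin{itemize}
\item Index bounds produce an embedding in the sense of stable homotopy theory (\S\ref{section: construction}).
The obstructions lie in a Goodwillie tower, and a telescoping sum removes each of them on a large Cartesian power.
\item A stable embedding genuinely compresses at least one out of any five orbit segments (\S\ref{section: stable}).
\item The coordinates saved in this way can store a further piece of the orbit.
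This would improve an almost optimal encoding by a definite amount (\S\ref{section: formula}).
\end{itemize}
In \S\ref{section: embedding} we use markers to pass from orbit segments to whole orbits.
Two ideas are borrowed from information theory: successive cancellation \cite{Cov} and bits-back coding \cite{FH}.

Throughout, $|\cdot|$ is the maximum norm and maps between spaces are continuous.

\section{Basic properties of the mean $\Z_p$-index}

Let $\Sym_r$ be the symmetric group and let $V_r=\{v\in\R^r\mid \sum v_i=0\}$ be its standard representation.
We write $V_r^m$ for the sum of $m$ copies.
The unit sphere of $V_p^m$ is a free $\Z_p$-sphere of dimension $(p-1)m-1$.
So by \cite[Section 6.2]{Mat}, a free $\Z_p$-space $Z$ maps equivariantly to $V_p^m\setminus\{0\}$ if and only if $\ind_pZ<(p-1)m$.

\subsection{The easy inequalities}

\begin{lemma}\label{lemma: basic}
The limits defining $\mind_p(X)$ exist in $[0,\infty]$. Moreover:
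\begin{enumerate}
\item $\mdim(X)\leq\edim(X)$ and $\mind_p(X)\leq(p-1)\,\edim(X)$.
\item If $X$ embeds in the shift on $([0,1]^N)^\Z$, then $\edim(X)\leq N$.
\item $\mind_p(X)\leq p\cdot\mdim(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $D_p(n+n',\varepsilon)=D_p(n,\varepsilon)\cup T^{-n}D_p(n',\varepsilon)$.
Equivariant maps from these two closed sets to $E_k\Z_p$ and $E_l\Z_p$ extend to invariant neighborhoods.
An invariant partition of unity combines them into a map to $E_k\Z_p*E_l\Z_p=E_{k+l+1}\Z_p$.
So $1+\ind_pD_p(n,\varepsilon)$ is subadditive in $n$. It is also monotone in $\varepsilon$.

(1) Let $f:(X,d_n)\to\R^m$ be an $\varepsilon$-embedding. Its image lies in an $m$-cube.
Subtracting the average from $(f(x_1),\dots,f(x_p))$ gives an equivariant map $D_p(n,\varepsilon)\to V_p^m\setminus\{0\}$.

(2) Given $\varepsilon$, there is $c$ such that the coordinates in $[-c,n+c]$ form an $\varepsilon$-embedding of $(X,d_n)$ for all $n$.

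(3) An $\varepsilon$-embedding in a complex $K$ sends $D_p(n,\varepsilon)$ to a compact subset of $K^p$ missing the diagonal.
This subset lies in a free invariant subcomplex of a fine equivariant triangulation of $K^p$.
The index of a free complex is at most its dimension.
\end{proof}

\subsection{From primes to Sylow subgroups}

\begin{lemma}\label{lemma: Sylow}
Let $a>\mind_p(X)/(p-1)$ be rational, let $r\geq2$, and let $P$ be a Sylow $p$-subgroup of $\Sym_r$.
For every $\varepsilon>0$ there are $n$ with $an\in\Z$ and a $P$-equivariant map $\varphi:X^r\to V_r^{an}$ having no zero on $D_r(n,\varepsilon)$.
The same then holds for every multiple of $n$.
\end{lemma}

\begin{proof}
For multiples of $n$ we use the \textit{concatenation} $(\varphi,\varphi\circ T^n,\varphi\circ T^{2n},\dots)$.

If $r$ is not a power of $p$, then $P$ is intransitive. It fixes a nonzero vector of $V_r$, so a constant map works.
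If $r=p$, the definition of $\mind_p$ provides a map on $D_p(n,\varepsilon)$. We extend it by the Tietze theorem and average over $\Z_p$.

Let $r=ps$, where $s\geq p$ is a power of $p$, and argue by induction.
Then $P=P'\wr\Z_p$ with $P'$ Sylow in $\Sym_s$.
An $r$-tuple consists of $p$ groups of $s$ points, and $V_r\cong V_p\oplus V_s^p$ accordingly.
Take $\varphi_1$ and $n_1$ for $p$-tuples at scale $\varepsilon$.
Let $\bar\varphi_1:X^r\to V_p^{an_1}$ be the average of $\varphi_1$ over all ways of picking one point from each group.
By uniform continuity there is $0<\varepsilon'\leq\varepsilon$ such that $\bar\varphi_1$ is nonzero at every tuple of $D_r(n_1,\varepsilon)$ whose groups all have $d_{n_1}$-diameter less than $\varepsilon'$.

Take $\varphi_2$ and $n_2$ for $s$-tuples at scale $\varepsilon'$.
Concatenate both maps to length $n=n_1n_2$.
Then $\bar\varphi_1$, together with $\varphi_2$ applied to each group, is the required map.
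\end{proof}

\section{Stable embeddings}\label{section: stable}

This section and the next contain no dynamics.
A \textit{complex} means a finite product of finite simplicial complexes, with its product cells.
Cells are closed unless stated otherwise.
Diagrams of spaces and spectra are understood to be homotopy coherent.

\subsection{Definitions}

Let $K$ be a complex.
A \textbf{carrier} from $K$ to a space $W$ assigns to each cell $\sigma$ an open set $E_\sigma\subset W$, with $E_\sigma\subset E_\tau$ whenever $\sigma\subset\tau$.
A point of the homotopy limit $\holim_\sigma E_\sigma$ over the poset of cells is a map $K\to W$ sending each $\sigma$ into $E_\sigma$.
The maps $E_\sigma\to\mathrm{pt}$ induce a homomorphism
\[ \pi_0\holim_\sigma\Sigma^\infty_+E_\sigma\longrightarrow\pi^0(K) \]
to stable cohomotopy.
A \textbf{stable section} is an element which is sent to $1$.
Equivalently, it is a component of $\holim_\sigma Q_1(E_\sigma)$, up to the choice of a homotopy to $1$.
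Here $Q=\Omega^\infty\Sigma^\infty$, and $Q_1(A)$ is the homotopy fiber of $Q(A_+)\to QS^0$ over $1$.
If a stable section exists, every $E_\sigma$ is nonempty.

A \textbf{covered complex} is a complex with a finite open cover whose members are complements of subcomplexes.
A subset is \textbf{small} if it lies in a member of the cover.
A \textbf{stable embedding} of a covered complex in $W$ is a carrier which has a stable section and satisfies
\[ E_\sigma\cap E_\tau\neq\emptyset\ \Longrightarrow\ \text{some small set meets both $\sigma$ and $\tau$}. \]
Products of covered complexes are given the product cover.
Products of carriers and of stable sections are formed factor by factor.
In particular a stable embedding of $K$ in $W$ gives one of $K^\ell$ in $W^\ell$.

\subsection{Five copies give a genuine section}

We write $K^{(j)}$ for the $j$-skeleton.

\begin{lemma}\label{lemma: five}
Let $(E_\sigma)$ be a carrier from $K$ to $W$ having a stable section.
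Let $j\geq1$ satisfy $16j\geq5\dim K$.
Then there is a map to the join
\[ K^5\to K^{(j)}*W*W*W*W \]
which sends each cell $\sigma_0\times\dots\times\sigma_4$ into $\sigma_0^{(j)}*E_{\sigma_1}*\dots*E_{\sigma_4}$.
\end{lemma}

\begin{proof}
We construct diagrams $J_i$ on the cells of $K^{i+1}$ whose values are $(2^ij-1)$-connected.
Start with $J_0(\sigma_0)=\sigma_0^{(j)}$.
Given $J_i$, put
\[ A=J_i(\sigma_0,\dots,\sigma_i)*E_{\sigma_{i+1}}. \]
This space is $2^ij$-connected.
The stable section and the inclusion $E_{\sigma_{i+1}}\to A$ give a point of $Q_1(A)$, coherently in the cell.
Let $J_{i+1}(\sigma_0,\dots,\sigma_{i+1})$ be the homotopy fiber of $A\to Q_1(A)$ over this point.
After a choice of base point, this map is the stabilization $A\to QA$.
So its fiber is $2^{i+1}j$-connected by the Freudenthal theorem.

The values of $J_4$ are $(\dim K^5-1)$-connected.
Hence $\holim J_4$ is nonempty, by extension over one cell at a time.
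Now compose the natural maps $J_{i+1}\to J_i*E_{\sigma_{i+1}}$.
\end{proof}

\section{Construction of stable embeddings}\label{section: construction}

For a covered complex $K$, let $B_r\subset K^r$ be the subcomplex of tuples whose entries do not form a small set.
For a natural number $m$ we consider the following condition on the pair $(K,m)$.
\begin{quote}
$(\mathrm I_r)$ For every Sylow subgroup $P$ of $\Sym_r$ there is a $P$-equivariant map $K^r\to V_r^m$ having no zero on $B_r$.
\end{quote}
By taking direct sums, $(\mathrm I_r)$ passes from $(K,m)$ to $(K^\ell,m')$ for every $m'\geq\ell m$.

\begin{proposition}\label{prop: stable embedding}
Let $K$ be a covered complex of dimension $k<m$.
Let $R\geq2$ be an integer with $R(m-k)\geq m$, and suppose that $(K,m)$ satisfies $(\mathrm I_r)$ for $2\leq r\leq R$.
Then for every $\eta>0$ there are natural numbers $L$ and $m'$, with $mL\leq m'\leq(1+\eta)mL$, such that $K^L$ stably embeds in a subset of $[0,1]^{m'}$.
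\end{proposition}

\subsection{Review of the Goodwillie tower}

For a spectrum $Y$ put
\[ \sF(Y)=\Sigma^\infty\Omega^\infty Y,\quad \sH_r(Y)=(Y^{\wedge r})^{h\Sym_r},\quad \Theta_r(Y)=(Y^{\wedge r})^{t\Sym_r}. \]
The Tate spectrum $\Theta_r(Y)$ is the cofiber of the norm map $(Y^{\wedge r})_{h\Sym_r}\to\sH_r(Y)$.
The diagonal of $\Omega^\infty Y$ and the counit $\sF(Y)\to Y$ give a natural map $\delta:\sF\to\sH_r$.
Let $\sP_r$ be the $r$-excisive approximation of $\sF$ \cite{Goo}.
We use three standard facts.

\smallskip
\textbf{(G1)} We have $\sP_1(Y)=Y$, the fiber of $\sP_r(Y)\to\sP_{r-1}(Y)$ is $(Y^{\wedge r})_{h\Sym_r}$, and the tower converges on $0$-connected spectra (\cite{AK}, \cite[\S6.2]{Kuhn}).
Consequently, if $Y$ is $(c-1)$-connected with $c\geq1$, then the fiber of $\sP_r(Y)\to Y$ is $(2c-1)$-connected and that of $\sF(Y)\to\sP_r(Y)$ is $((r+1)c-1)$-connected.

\smallskip
\textbf{(G2)} The map $\delta$ induces the homotopy pullback square of McCarthy and Kuhn \cite[Proposition 5.13 and \S6.2]{Kuhn}:
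\[ \begin{CD} \sP_r @>>> \sH_r\\ @VVV @VVV\\ \sP_{r-1} @>{\tau}>> \Theta_r. \end{CD} \]
Indeed $\sH_r$ is $r$-excisive with $(r-1)$-excisive approximation $\Theta_r$.
On $r$-th cross effects $\delta$ is the smash product of the counits $\sF(Y_i)\to Y_i$, so it is an equivalence on $r$-th layers.

\smallskip
\textbf{(G3)} Each functor $\Phi$ among $\sF,\sP_r,\sH_r,\Theta_r$ has a natural pairing $\Phi(Y)\wedge\Phi(Y')\to\Phi(Y\wedge Y')$, and the maps above respect the pairings.
This is clear for $\sF$, $\sH_r$ and $\delta$.
For $\Theta_r$ it is \cite[Theorem I.3.1]{NS}, which also gives associativity and symmetry.
For $\sP_r$ and $\tau$ it follows from the universal property of excisive approximation, applied in $Y$ and then in $Y'$.
Here one uses that smashing with a fixed spectrum commutes with the approximation.

\subsection{Climbing the tower}

Let $K$ be a covered complex.
Let $\mathcal P$ be the finite poset of its small open sets which are complements of subcomplexes.
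For $U\in\mathcal P$, let $\DD U^+$ be the Spanier--Whitehead dual of the one-point compactification.
It is covariant in $U$ and has one $(-i)$-cell for each open $i$-cell of $U$.
For $\Phi$ as in (G3) set
\[ \Phi[K,m]=\pi_m\hocolim_{U\in\mathcal P}\Phi(\Sigma^m\DD U^+). \]
The pairings give products $\Phi[K,m]\times\Phi[K',m']\to\Phi[K\times K',m+m']$.

The natural $\Sym_r$-equivariant map
\begin{equation}\label{eq: colimit}
\hocolim_{U\in\mathcal P}\,(\DD U^+)^{\wedge r}\longrightarrow\DD(K^r/B_r)
\end{equation}
is an equivalence.
To see this, filter by skeleta and consider one open cell of $K^r$.
If it lies in $B_r$, no $U^r$ contains it.
Otherwise there is a least $U\in\mathcal P$ such that $U^r$ contains it, so it contributes exactly one sphere to the colimit.

For $r=1$ we obtain $\sP_1[K,m]=\pi^0(K)$.
An element of $\sP_r[K,m]$ lying over $1\in\pi^0(K)$ will be called an \textbf{$r$-lift} of $(K,m)$.
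Finite homotopy colimits of spectra commute with homotopy fixed points and with the Tate construction.
So by (\ref{eq: colimit}), the groups $\sH_r[K,m]$ and $\Theta_r[K,m]$ are the Borel and the Tate $\Sym_r$-equivariant stable cohomotopy groups of the pair $(K^r,B_r)$ in degree $V_r^m$.

Let $\iota_m\in\sF[\mathrm{pt},m]$ be given by the inclusion $S^m\to QS^m$.
We use the same symbol for its images in the tower.
Then $\delta(\iota_m)=\alpha^m$, where $\alpha$ is the Euler class $S^0\to S^{V_r}$.

\begin{lemma}\label{lemma: climb}
Let $\dim K<m$ and $r\geq2$.
Suppose $(K,m)$ satisfies $(\mathrm I_r)$ and has an $(r-1)$-lift.
Then $(K^\ell,(\ell+2)m)$ has an $r$-lift for every $\ell\geq1$.
\end{lemma}

\begin{proof}
First we show that $\alpha^m=0$ in the Borel cohomotopy of $B_r$, by a transfer argument as in \cite{Oz}.
By $(\mathrm I_r)$ the class vanishes on restriction to each Sylow subgroup $P$.
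Hence it is annihilated by $[\Sym_r/P]\in\pi^0(B\Sym_r)$.
The indices of the Sylow subgroups have no common factor, so an integer combination of these elements has degree one.
An element of degree one in $\pi^0(B\Sym_r)$ is a unit, because the stable self-maps of degree one of the sphere form a connected, hence grouplike, monoid.
Thus $\alpha^m=0$ on $B_r$.

The exact sequences of the pair $(K^r,B_r)$ now give two facts.
\begin{itemize}
\item[(a)] Some $\psi\in\sH_r[K,m]$ maps to $\alpha^m$ in the Borel cohomotopy of $K^r$.
\item[(b)] If an element of $\Theta_r[K,2m]$ maps to zero in the Tate cohomotopy of $K^r$, it is annihilated by $\alpha^m$.
\end{itemize}
For (b), such an element comes from the Tate cohomotopy of $B_r$, which is a module over the Borel cohomotopy of $B_r$.

Let $u$ be an $(r-1)$-lift and let $\bar\psi\in\Theta_r[K,m]$ be the image of $\psi$. We claim
\begin{equation}\label{eq: torsion}
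\alpha^{2m}\left(\tau(u)-\bar\psi\right)=0.
\end{equation}
Forgetting $B_r$ amounts to replacing the cover by $\{K\}$.
After this replacement, $u\times\iota_m$ and the pullback of $\iota_{2m}$ are two lifts of $1$ to $\pi_{2m}\sP_{r-1}(Y)$, where $Y=\Sigma^{2m}\DD K^+$.
Since $Y$ is $m$-connected, they are equal by (G1).
Applying $\tau$, we see that $\alpha^m\tau(u)$ maps to $\alpha^{2m}$ in the Tate cohomotopy of $K^r$.
So does $\alpha^m\bar\psi$, by (a). Hence (b) gives (\ref{eq: torsion}).

Consider the $(r-1)$-lift $u^{\times\ell}\times\iota_{2m}$ of $(K^\ell,(\ell+2)m)$.
Its image under $\tau$ is $\alpha^{2m}\tau(u)^{\times\ell}$. We have
\[ \tau(u)^{\times\ell}-\bar\psi^{\times\ell}
=\sum_{i=1}^{\ell}\bar\psi^{\times(i-1)}\times\left(\tau(u)-\bar\psi\right)\times\tau(u)^{\times(\ell-i)}. \]
By (\ref{eq: torsion}), the single factor $\alpha^{2m}$ annihilates every term on the right.
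So the image equals $\alpha^{2m}\bar\psi^{\times\ell}$, which comes from $\sH_r[K^\ell,(\ell+2)m]$.
By (G2) we obtain an $r$-lift.
\end{proof}

\subsection{From the top of the tower to Euclidean space}

\begin{lemma}\label{lemma: framed}
If $1\in\pi^0(K)$ is in the image of $\sF[K,m]$, then $K$ stably embeds in a compact stably framed $m$-manifold $W$, possibly with boundary.
\end{lemma}

\begin{proof}
Represent $\Omega^\infty\Sigma^m\DD U^+$ by the space $Z_U$ of maps $K\to QS^m$ sending $K\setminus U$ to the base point.
Let $Z$ be the unpointed homotopy colimit of the $Z_U$.
The base points form a copy of the nerve $|\mathcal P|$ in $Z$.
By the Pontryagin--Thom theorem, $\sF[K,m]$ is the $m$-th framed bordism group of $(Z,|\mathcal P|)$.
A preimage of $1$ therefore gives a compact stably framed $m$-manifold $W$ and maps
\[ (t_U)_{U\in\mathcal P}:W\to|\mathcal P|,\qquad \phi:K\times W\to QS^m, \]
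where the $t_U$ are barycentric coordinates, with these properties.
\begin{itemize}
\item If $t_U(w)>0$, then $\phi(\cdot,w)$ is trivial outside $U$.
\item The map $\phi$ is trivial near $K\times\partial W$ (after adding a collar).
\item Integration of $\phi$ along $W$ gives $1\in\pi^0(K)$.
\end{itemize}
Let $E_\sigma$ be the set of interior points $w$ such that $t_U(w)>0$ for some $U$ meeting $\sigma$.
This is a carrier.
The sets $U$ with $t_U(w)>0$ form a chain.
So if $w\in E_\sigma\cap E_\tau$, the largest of them meets both $\sigma$ and $\tau$.

For $z\in\sigma$, the map $\phi(z,\cdot)$ is supported away from $\partial W$, in the closed set where $t_U=0$ for all $U$ disjoint from $\sigma$.
So it is supported in a fixed compact subset of $E_\sigma$.
By Atiyah duality \cite{Ati}, for an open subset $E$ of the interior of $W$, the spectrum of compactly supported stable maps $E\to S^m$ is equivalent to $\Sigma^\infty_+E$.
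This equivalence is natural for inclusions of open sets and identifies integration with the map induced by $E\to\mathrm{pt}$.
Hence the restrictions of $\phi$ to the sets $\sigma\times E_\sigma$ form a stable section.
\end{proof}

\begin{lemma}\label{lemma: immersion}
If a compact smooth $m$-manifold $W$ immerses in $\R^q$, then $W^\ell$ embeds in $\R^{q\ell+2m+1}$.
\end{lemma}

\begin{proof}
Take an immersion $f$ and an embedding $g:W\to\R^{2m+1}$.
The pairs $w\neq w'$ with $f(w)=f(w')$ form a compact set, on which $|g(w)-g(w')|$ has a positive lower bound.
So for small $c>0$ the map
\[ (w_1,\dots,w_\ell)\mapsto\Big(f(w_1),\dots,f(w_\ell),\sum_i c^ig(w_i)\Big) \]
is injective: the first index at which two points differ dominates the difference of the sums.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: stable embedding}]
The pair $(K,m)$ has a $1$-lift.
Apply Lemma \ref{lemma: climb} for $r=2,\dots,R$ with the same $\ell$.
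We get an $R$-lift of $(K_1,m_1)$, where $K_1=K^{\ell^{R-1}}$ and $m_1=(\ell+2)^{R-1}m$.

Put $c=m_1-\dim K_1$. Then $c\geq m_1(m-k)/m\geq m_1/R$.
The spectra $\Sigma^{m_1}\DD U^+$ are $(c-1)$-connected.
By (G1) the fibers of $\sF\to\sP_R$ on them are $m_1$-connected, and so is their homotopy colimit.
Hence the $R$-lift comes from $\sF[K_1,m_1]$.

By Lemma \ref{lemma: framed}, $K_1$ stably embeds in a compact stably framed $m_1$-manifold $W$.
By Hirsch's theorem \cite{Hir}, $W$ immerses in $\R^{m_1+1}$.
By Lemma \ref{lemma: immersion}, $K^L$ stably embeds in a subset of $[0,1]^{m'}$ for
\[ L=\ell^R,\qquad m'=(m_1+1)\ell+2m_1+1. \]
The ratio $m'/(mL)$ is at least one and tends to one as $\ell\to\infty$.
\end{proof}

\section{The index formula: Proof of Theorem \ref{theorem: formula}}\label{section: formula}

Lemma \ref{lemma: basic} (1) gives one inequality in Theorem \ref{theorem: formula}.
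For the other, we may assume that the right-hand side is finite.
In this section we fix a real number
\[ a>\max\left(\mdim(X),\ \sup_p\frac{\mind_p(X)}{p-1}\right) \]
and prove $\edim(X)\leq a$.

\subsection{Stable embeddings of orbit segments}

\begin{lemma}\label{lemma: segments}
Let $\varepsilon>0$ and $n_0\geq1$.
There are a multiple $n$ of $n_0$, a natural number $m\leq an$, a complex $K$ with $\dim K\leq m$, a map $\kappa:X\to K$, and a carrier $(E_\sigma)$ from $K$ to a subset $W\subset[0,1]^m$ having a stable section, such that
\begin{equation}\label{eq: separation}
\kappa(x)\in\sigma,\ \kappa(y)\in\tau,\ E_\sigma\cap E_\tau\neq\emptyset\ \Longrightarrow\ d_n(x,y)<3\varepsilon.
\end{equation}
\end{lemma}

\begin{proof}
Choose $\mdim(X)<b<a_1<a$, with $a_1$ rational and larger than every $\mind_p(X)/(p-1)$.
Take an integer $R\geq2$ with $R(a_1-b)\geq a_1$.
Lemma \ref{lemma: Sylow} gives maps $\varphi:X^r\to V_r^{a_1n_1}$ at scale $\varepsilon$ for all $2\leq r\leq R$ and all Sylow subgroups.
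We may use a common $n_1$ divisible by $n_0$.
Choose $0<\varepsilon'\leq\varepsilon/4$ so that, for each of these maps and each tuple in $D_r(n_1,\varepsilon)$, the convex hull of the values on its $2\varepsilon'$-neighborhood in $d_{n_1}$ misses zero.

For a large multiple $n_2$ of $n_1$, there is a finite cover of $X$ by nonempty open sets $O_v$ of $d_{n_2}$-diameter less than $\varepsilon'$, whose nerve $K_0$ has dimension at most $bn_2$.
Let $\kappa_0:X\to K_0$ be given by a partition of unity, and pick $x_v\in O_v$.
For each vertex $u$, let $U_u$ be the union of the open stars of the vertices $v$ with $d_{n_2}(x_u,x_v)<\varepsilon$.
These sets make $K_0$ a covered complex.
If $\kappa_0(x)\in\sigma$ and $U_u$ meets $\sigma$, then
\begin{equation}\label{eq: near}
d_{n_2}(x,x_u)<\varepsilon+2\varepsilon'\leq 3\varepsilon/2.
\end{equation}

We check $(\mathrm I_r)$ for $(K_0,a_1n_2)$.
Concatenate $\varphi$ to length $n_2$, evaluate it at the tuples $(x_{v_1},\dots,x_{v_r})$, and extend multilinearly to $K_0^r$.
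The result is equivariant.
Let $(z_1,\dots,z_r)\in B_r$, let $\sigma_i$ be the smallest simplex containing $z_i$, and let $u$ be a vertex of $\sigma_1$.
Some $z_i$ with $i\neq1$ is outside $U_u$.
So some vertex of $\sigma_1\times\dots\times\sigma_r$ corresponds to a tuple in $D_r(n_2,\varepsilon)$.
The tuples of all other vertices are $2\varepsilon'$-close to it.
By the choice of $\varepsilon'$, one component of the concatenation is nonzero at $(z_1,\dots,z_r)$.

Apply Proposition \ref{prop: stable embedding} with $(1+\eta)a_1\leq a$.
Put $K=K_0^L$, $n=Ln_2$, $m=m'$ and $\kappa(x)=(\kappa_0(T^{in_2}x))_{0\leq i<L}$.
Then (\ref{eq: separation}) follows from (\ref{eq: near}) in each factor.
\end{proof}

\subsection{Reusing the saved coordinates}

\begin{proof}[Proof of Theorem \ref{theorem: formula}]
Fix $\varepsilon>0$ and put
\[ e=\lim_{n\to\infty}\frac{\Emb_\varepsilon(X,d_n)}{n}=\inf_{n\geq1}\frac{\Emb_\varepsilon(X,d_n)}{n}<\infty. \]
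Suppose $e>a$.
Take any $\varepsilon$-embedding $g:(X,d_{n_0})\to\R^{m_0}$ and put $e'=m_0/n_0\geq e$.
We will prove
\begin{equation}\label{eq: gain}
e\left(6-\frac{a}{e'}\right)\leq5e'.
\end{equation}
Letting $e'\to e$ then gives $e\leq a$, a contradiction.

\smallskip
\textit{Step 1: approximating $g$ on the carrier.}
Rescale $g$ so that $d_{n_0}(x,y)\geq\varepsilon$ implies $|g(x)-g(y)|>4$.
Choose $\varepsilon'$ so that $d_{n_0}(x,y)<3\varepsilon'$ implies $|g(x)-g(y)|\leq1$.
Apply Lemma \ref{lemma: segments} to $\varepsilon'$ and $n_0$.
Let $G:X\to\R^M$ be the concatenation of $g$ to length $n$, so that $M=e'n$.
Write $\R^M=\R^m\times\R^s$, where
\[ s=M-m\geq(e'-a)n>0. \]

For each cell $\sigma$ meeting $\kappa(X)$, pick $x_\sigma\in\kappa^{-1}(\sigma)$.
Let $W'$ be the union of the corresponding sets $E_\sigma$.
Average the vectors $G(x_\sigma)$ by a partition of unity subordinate to these sets.
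This gives a bounded map $\rho:W'\to\R^M$.
Next pick $w_\tau\in E_\tau$ for every cell $\tau$.
Define $\rho_0:K\to\R^M$ by sending the barycenter of $\tau$ to $\rho(w_\tau)$ (or to $0$ if $w_\tau\notin W'$) and extending affinely over the barycentric subdivision.
By (\ref{eq: separation}), whenever $\kappa(x)\in\sigma$,
\begin{equation}\label{eq: rho}
|\rho(w)-G(x)|\leq1\quad(w\in E_\sigma),\qquad |\rho_0(z)-G(x)|\leq1\quad(z\in\sigma).
\end{equation}

\smallskip
\textit{Step 2: two injections.}
Let $\ell\geq6$ and put
\begin{align*}
\bar\kappa(x)&=\left(\kappa(x),\kappa(T^nx),\dots,\kappa(T^{(\ell-1)n}x)\right)\in K^\ell,\\
\bar G(x)&=\left(G(x),G(T^nx),\dots,G(T^{(\ell-1)n}x),0\right)\in(\R^M)^\ell\times\R^m.
\end{align*}
For $w\in(W')^\ell$ and $v\in([0,1]^s)^\ell$ define
\[ I(w,v)=\Big(\big(\rho(w_i)+(w_{i+1},v_i)\big)_{1\leq i\leq\ell},\ w_1\Big),\qquad w_{\ell+1}:=0. \]
This map is injective.
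The last component gives $w_1$. Subtracting $\rho(w_1)$ from the first gives $w_2$ and $v_1$, and so on.

Put $j=\lfloor(\ell m-1)/2\rfloor$ and $W_0=(K^\ell)^{(j)}$.
For $z\in W_0$ define
\[ I_0(z,v)=\Big(\big(\rho_0(z_i)+(\xi_i(z),v_i)\big)_{1\leq i\leq\ell},\ 0\Big). \]
Here $\xi:W_0\to([-1,1]^m)^\ell$ is chosen so that the $\R^m$-parts of the first $\ell$ components together embed $W_0$.
This is possible by general position, as $2j+1\leq\ell m$.
So $I_0$ is injective too. Set $I_1=\dots=I_4=I$.

\smallskip
\textit{Step 3: the new encoding.}
We have $16j\geq5\ell m\geq5\dim K^\ell$.
Apply Lemma \ref{lemma: five} to the product carrier from $K^\ell$ to $W^\ell$.
For $x\in X$ put $x^{(i)}=T^{i\ell n}x$, and evaluate the map of that lemma at $(\bar\kappa(x^{(0)}),\dots,\bar\kappa(x^{(4)}))$.
We get a point
\[ t_0w^{(0)}\oplus\dots\oplus t_4w^{(4)} \]
of the join. Put $\lambda_i=t_i/\max(t_0,\dots,t_4)$.

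Let $v=v(x)\in[0,1]^{\ell s}$ consist of $\lfloor\ell s/m_0\rfloor$ successive values
\[ g(x^{(5)}),\ g(T^{n_0}x^{(5)}),\ g(T^{2n_0}x^{(5)}),\ \dots, \]
affinely rescaled and padded with zeros. Define
\[ \Psi(x)=\Big((1-\lambda_i)\,\bar G(x^{(i)})+\lambda_i\,I_i(w^{(i)},v),\ \lambda_i\Big)_{0\leq i\leq4}. \]
This is continuous, because $w^{(i)}$ is continuous where $\lambda_i>0$ and the maps $I_i$ are bounded.
By (\ref{eq: rho}), the $i$-th vector is within $2$ of $\bar G(x^{(i)})$.

Suppose $\Psi(x)=\Psi(y)$.
Then $|\bar G(x^{(i)})-\bar G(y^{(i)})|\leq4$ for $0\leq i\leq 4$, so $d_{5\ell n}(x,y)<\varepsilon$.
Moreover $x$ and $y$ have the same weights $\lambda_i$, and one of these equals $1$.
Injectivity of the corresponding $I_i$ gives $v(x)=v(y)$.
Thus $\Psi$ is an $\varepsilon$-embedding for the length $5\ell n+n_0\lfloor\ell s/m_0\rfloor$. Therefore
\[ e\left(5\ell n+n_0\lfloor\ell s/m_0\rfloor\right)\leq5(\ell M+m+1). \]
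Divide by $\ell n$ and let $\ell\to\infty$. We get $e\left(5+s/(e'n)\right)\leq5e'$.
Since $s\geq(e'-a)n$, this proves (\ref{eq: gain}).
\end{proof}

\begin{example}
The indices can be estimated by characteristic classes.
Let $X$ be the full shift on $\R P^2$, which has mean dimension $2$.
For small $\varepsilon$ independent of $n$, the map $v\mapsto(\exp v,\exp(-v))$ sends the tangent sphere bundle of $(\R P^2)^n$, formed with the maximum norm over the factors and a small radius, equivariantly into $D_2(n,\varepsilon)$.
The dual Stiefel--Whitney class $\bar w_n$ of $(\R P^2)^n$ is nonzero.
So the tautological class of the projectivized tangent bundle has nonzero $(3n-1)$-th power, and $\mind_2(X)\geq3$.
Boy's immersion and Lemma \ref{lemma: immersion} give $\edim(X)\leq3$.
Hence $\edim(X)=\mind_2(X)=3$, strictly between $\mdim(X)$ and $2\,\mdim(X)$.
\end{example}

\section{From orbit segments to orbits: Proof of Theorem \ref{theorem: embedding}}\label{section: embedding}

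\subsection{Two known results}

We use the following facts about a system with the marker property.

\smallskip
\textbf{(M1)} (\cite[Theorem 4.2]{Niu}.)
For all $L\geq1$ and $\gamma>0$ there is an open set $V$ such that $V,TV,\dots,T^{L-1}V$ are disjoint, and every sufficiently long orbit segment spends a proportion less than $\gamma$ of its time outside their union.

\smallskip
\textbf{(M2)} (\cite[Main Theorem 2]{GQT}.)
If the mean dimension is less than $c/2$, the system embeds in the shift on continuous functions $\beta:\R\to[-1,1]$ with $\supp\,\hat\beta\subset[-c/2,c/2]$.
This space has the topology of locally uniform convergence.

\smallskip
We apply (M2) only to an auxiliary factor of very small mean dimension.

For the rest of the section, assume that $(X,T)$ has the marker property and $\edim(X)<N$.
Fix an integer $L_0>4$ with $\edim(X)<N(1-4/L_0)$.
Call $S\subset\Z$ \textbf{sparse} if it has at most four points in any $L_0$ consecutive integers.
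The sparse sets form a compact subset of $\{0,1\}^\Z$.
For a map $f$ on $X$, write $x\sim_fy$ if $f(T^tx)=f(T^ty)$ for all $t$ outside some sparse set.

\subsection{Successive cancellation}

\begin{lemma}\label{lemma: one step}
Let $f:X\to\R^N$ and $\varepsilon,\delta>0$.
There are a map $f':X\to\R^N$ with $|f'-f|\leq\delta$ and a factor map $\pi:X\to Y$ such that:
\begin{enumerate}
\item $\mdim(Y)<\delta$.
\item Some open subset of $Y$ meets all orbits and has no return within $1/\delta$ steps.
\item If $\pi(x)=\pi(y)$ and $x\sim_{f'}y$, then $d(x,y)<\varepsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\varepsilon'\leq\varepsilon$ so that $d(x,y)<\varepsilon'$ implies $|f(x)-f(y)|\leq\delta/2$.
For a large multiple $n$ of $L_0$ there is an $\varepsilon'$-embedding $g:(X,d_n)\to[0,1]^m$ with $m=N(1-4/L_0)n$.
A partition of unity gives $\rho:g(X)\to\R^{Nn}$ such that $\rho(g(x))$ is within $\delta/2$ of $(f(x),\dots,f(T^{n-1}x))$.
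Let $A$ be an $Nn\times m$ matrix whose $m\times m$ minors are all nonzero, scaled so that $|Az|\leq\delta/2$ on $[0,1]^m$.
Also fix an $\varepsilon$-embedding $g_0:(X,d)\to[0,1]^D$.

Take $L=\ell n>1+1/\delta$ and $0<\gamma<1$ with $(1+m)/L+D\gamma<\delta$, and apply (M1).
By compactness, the estimate in (M1) persists when $V$ is replaced by a large enough compact subset.
Let $\theta:X\to[0,1]$ equal $1$ on this subset and vanish outside $V$.
Put $\omega(x)=1-\sum_{t=0}^{L-1}\theta(T^{-t}x)$.
Define
\[ u=(\theta,\ \theta g,\ \omega g_0),\qquad \pi(x)=\left(u(T^tx)\right)_{t\in\Z},\qquad Y=\pi(X). \]
In a long window of length $k$, a point of $Y$ has at most $(1+m)(k/L+1)+D\gamma k$ nonzero coordinates.
So the window lies in a skeleton of a cube of at most that dimension. This gives (1).
The set $\{\theta>0\}$ gives (2).

For $x\in X$ put $z_i=g(T^{in}x)$, and define $\Phi_t(x)\in\R^N$ by
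\[ \left(\Phi_0(x),\dots,\Phi_{L-1}(x)\right)=\left(\rho(z_i)+Az_{i+1}\right)_{0\leq i<\ell}. \]
Then $|\Phi_t(x)-f(T^tx)|\leq\delta$. Set
\[ f'(x)=\omega(x)f(x)+\sum_{t=0}^{L-1}\theta(T^{-t}x)\,\Phi_t(T^{-t}x). \]
This is within $\delta$ of $f$.

Suppose $\pi(x)=\pi(y)$ and $x\sim_{f'}y$. Then $\omega(x)=\omega(y)$.
If this number is positive, then $g_0(x)=g_0(y)$ and we are done.
Otherwise there is $0\leq t<L$ such that $\theta=1$ at both $x'=T^{-t}x$ and $y'=T^{-t}y$.
The component $\theta g$ shows that $x'$ and $y'$ have the same $z_0$.
Their vectors $\rho(z_i)+Az_{i+1}$ agree in at least $m$ coordinates, by sparseness.
So equality of $z_i$ implies equality of $z_{i+1}$.
By induction $d_L(x',y')<\varepsilon'$, and hence $d(x,y)<\varepsilon$.
\end{proof}

\begin{corollary}\label{cor: relative}
For every $\eta>0$ there are a map $f:X\to[0,1]^N$ and a factor map $\pi:X\to Y$ such that $Y$ has the marker property, $\mdim(Y)<\eta$, and
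\[ \pi(x)=\pi(y),\ x\sim_fy\ \Longrightarrow\ x=y. \]
\end{corollary}

\begin{proof}
For fixed $\pi$, property (3) of Lemma \ref{lemma: one step} survives small uniform perturbations of $f'$.
Indeed the triples $(x,y,S)$ with $\pi(x)=\pi(y)$, $d(x,y)\geq\varepsilon$ and $S$ sparse form a compact set.
On it the function $\sup_{t\notin S}|f'(T^tx)-f'(T^ty)|$ is positive and lower semicontinuous.

Starting from $f_0=0$, apply the lemma repeatedly with $\varepsilon_k=1/k$.
We obtain maps $f_k$ and factors $\pi_k:X\to Y_k$.
Choose the $\delta_k$ so that $\sum\delta_k<\eta$ and the limit $f$ retains property (3) for every $k$.
Let $\pi=(\pi_k)_k$ and let $Y\subset\prod Y_k$ be its image.
By (2) it has the marker property, and $\mdim(Y)\leq\sum\mdim(Y_k)<\eta$ by \cite[Proposition 2.8]{LW}.
Finally rescale $f$ affinely.
\end{proof}

\subsection{Proof of Theorem \ref{theorem: embedding}}

\begin{proposition}\label{prop: coding}
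If $(X,T)$ has the marker property and $\edim(X)<N$, then $X$ embeds in the shift on $([0,1]^N)^\Z$.
\end{proposition}

\begin{proof}
It remains to transmit the factor $Y$, which we do at sparse times.
Take an open set $U$ meeting all orbits and having no return within $L_0$ steps.
By compactness there is $h:X\to[0,1]$ with $\supp\,h\subset U$ such that every orbit visits $\{h>0\}$ with gaps at most some constant $C$.
Put $c=1/(4C)$, and take $f$ and $\pi:X\to Y$ from Corollary \ref{cor: relative} with $\eta=c/2$.
Let $y\mapsto\beta_y$ be the embedding of $Y$ given by (M2).
Put $b(x)=2+\beta_{\pi(x)}(0)\in[1,3]$.

Take $\chi:X\to[0,1]$ equal to $0$ on $\supp\,h\cup T(\supp\,h)$ and to $1$ outside $U\cup TU$. Define
\begin{align*}
q(x)&=h(x)+h(T^{-1}x)\,b(T^{-1}x),\\
F(x)&=\chi(x)f(x)-q(x)(1,\dots,1)\in[-3,1]^N.
\end{align*}
Suppose $F(T^tx)=F(T^ty)$ for all $t$.
The function $q$ is the negative part of the first coordinate of $F$, so it agrees along the two orbits.
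Along an orbit, $q$ is positive exactly at the isolated pairs of times $\{t,t+1\}$ with $h(T^tx)>0$.
The ratio of its two values there is $b(T^tx)$.
Hence $\beta=\beta_{\pi(x)}-\beta_{\pi(y)}$ vanishes on a set with gaps at most $C$.
Bernstein's inequality gives
\[ \|\beta\|_\infty\leq C\|\beta'\|_\infty\leq\frac{3.2}{4}\,\|\beta\|_\infty, \]
so $\beta=0$ and $\pi(x)=\pi(y)$.
The times at which either orbit lies in $U\cup TU$ form a sparse set, and $F=f$ at all other times.
Thus $x\sim_fy$, and $x=y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem: embedding}]
Part (2) follows from Lemma \ref{lemma: basic} (1) and (2).
For part (1), Lemma \ref{lemma: basic} (3) gives
\[ \limsup_{p\to\infty}\frac{\mind_p(X)}{p-1}\leq\mdim(X)<N. \]
Each term is less than $N$, so the supremum is less than $N$.
Theorem \ref{theorem: formula} gives $\edim(X)<N$, and Proposition \ref{prop: coding} applies.
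\end{proof}

\section{Open problems}

Theorem \ref{theorem: embedding} says nothing about sufficiency when $\edim(X)=N$.
Each step of our proof spends a small positive proportion of the coordinates.

\begin{problem}
Which minimal systems with $\edim(X)=N$ embed in the shift on $([0,1]^N)^\Z$?
\end{problem}

Mean dimension enters the proof of Theorem \ref{theorem: formula} in two places.
It makes the Goodwillie tower converge, and it bounds the dimension of the complex in Lemma \ref{lemma: five}.
We do not know whether it is needed in the statement.

\begin{problem}
Is $\mdim(X)\leq\sup_p\mind_p(X)/(p-1)$ for every dynamical system?
\end{problem}

Theorem \ref{theorem: formula} holds without markers, but \S\ref{section: embedding} relies on them, and free systems need not have them \cite{TTY}.
The obstruction found in \cite{TTY} comes from $\Z_p$ acting along periodic orbits of approximating systems.
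Ours comes from $\Z_p$ permuting different orbits.

\begin{problem}
Can these two kinds of symmetry be combined into an index which decides the embedding problem for all free dynamical systems?
\end{problem}

\end{document}
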